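\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=1.025in]{geometry}
\usepackage{enumerate}
\usepackage[hidelinks]{hyperref}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\F{\mathbb{F}}
\def\P{\mathbb{P}}
\def\HH{\mathbb{H}}
\def\Qb{\overline{\mathbb{Q}}}
\def\GL{\operatorname{GL}}
\def\SL{\operatorname{SL}}
\def\PGL{\operatorname{PGL}}
\def\PSL{\operatorname{PSL}}
\def\End{\operatorname{End}}
\def\tr{\operatorname{tr}}
\def\rank{\operatorname{rank}}
\def\Xns{X_{\rm ns}^+}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\title[The smallest surjective prime in large degree]{The smallest surjective prime of an elliptic curve over a number field of large degree}
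\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E$ be an elliptic curve without complex multiplication over a number field of degree at most $d$, with $d$ large. We prove that the $p$-adic Galois representation of $E$ is surjective for some prime $p\le(1+\varepsilon)\log_2d\cdot\log\log d$, with at most $2+2/\varepsilon$ exceptions up to geometric isogeny and Galois conjugation. The exceptions are counted over all such fields together, and the bound is asymptotically sharp. With $5$ in place of $1+\varepsilon$ there is at most one exception. The proof rests on a form of Vojta's inequality twisted by the Hecke algebra.
\end{abstract}

\maketitle

\section{Introduction}

Let $K\subseteq\Qb$ be a number field with absolute Galois group $G_K$, and let $E/K$ be an elliptic curve. For each prime $p$, the Tate module of $E$ affords a representation
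\[
\rho_{E,p^\infty}\colon G_K\longrightarrow\GL_2(\Z_p).
\]
We call $p$ \emph{surjective} if this map is onto. When $E$ has no complex multiplication over $\Qb$ (is \emph{non-CM}), such primes exist.

\begin{theorem}[Serre \cite{Serre}, 1972]\label{T:Serre}
A non-CM elliptic curve over a number field has only finitely many nonsurjective primes.
\end{theorem}

Write $s(E/K)$ for the smallest surjective prime. Genao, Mayle and Rouse \cite{GMR} showed that $s(E/\Q)\le7$, and that $s(E/\Q)\le5$ outside six $j$-invariants. We look for a statement of the same shape over all number fields at once: a sharp bound in terms of the degree, with a number of exceptions that does not grow with the degree.

Say that two elliptic curves lie in the same \emph{class} if one is $\Qb$-isogenous to a Galois conjugate of the other. Put
\[
\lambda(d)=\frac{\log d\cdot\log\log d}{\log2}.
\]

\begin{theorem}\label{T:main}
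Consider all non-CM elliptic curves $E/K$ over all number fields with $[K:\Q]\le d$.
\begin{enumerate}[\rm(a)]
\item Let $\varepsilon>0$. If $d$ is sufficiently large in terms of $\varepsilon$, then the curves with $s(E/K)>(1+\varepsilon)\lambda(d)$ lie in at most $2+2/\varepsilon$ classes.
\item If $d$ is sufficiently large, then the curves with $s(E/K)>5\lambda(d)$ lie in at most one class.
\end{enumerate}
\end{theorem}

The factor $\log\log d$ is due to the determinant. Let $s'(E/K)$ be the smallest prime for which the image of $\rho_{E,p^\infty}$ contains $\SL_2(\Z_p)$.

\begin{theorem}\label{T:SL}
There is an absolute constant $C$ such that, for all sufficiently large $d$, the non-CM elliptic curves $E/K$ with $[K:\Q]\le d$ and $s'(E/K)>C\log d$ lie in at most two classes.
\end{theorem}

Neither $\lambda(d)$ in Theorem \ref{T:main}(a) nor the order $\log d$ in Theorem \ref{T:SL} can be lowered.

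\begin{example}\label{Ex}
Let $E/\Q$ be any non-CM curve. Adjoin to $\Q$ a quadratic subfield of $\Q(\mu_{p^\infty})$ for each of the first $\lfloor\log_2d\rfloor$ primes. Over the resulting field $K$, of degree at most $d$, none of these primes is surjective. Hence $s(E/K)\ge(1+o(1))\lambda(d)$. Similarly, $E$ acquires a $p$-isogeny for every $p\le x$ over a field $K'$ of degree at most $\prod_{p\le x}(p+1)$. Thus $s'(E/K')\ge(1+o(1))\log d$ is attained in degree at most $d$. Both constructions give infinitely many classes.
\end{example}

For infinitely many $d$ we obtain the correct order of magnitude without any exception.

\begin{corollary}\label{C:sup}
Let $S(d)$ be the supremum of $s(E/K)$ over all non-CM curves with $[K:\Q]\le d$. Then $1\le\liminf_{d\to\infty}S(d)/\lambda(d)\le5$.
\end{corollary}

Larson and Vaintrob \cite{LV} bounded $s(E/K)$ by an ineffective constant depending on $K$. Finiteness arguments of this kind extend to bounded degree by Frey's theorem \cite{Frey}, but they give no bound independent of $d$ for the number of exceptions. Turcas \cite{Turcas} recently deduced from the Bombieri--Lang conjecture that the image contains $\SL_2(\Z_p)$ for all $p$ beyond a bound depending on $d$. He also reports \cite[\S1.4]{Turcas} an announcement by Alp\"oge, with proofs not released, of a bound $O(d^4)$. That would give $s(E/K)\ll d^4$ for every curve. We use neither statement. Our bounds are exponentially smaller, but we have not been able to exclude the last class in Theorem \ref{T:main}(b), and we do not answer Serre's uniformity question.

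Our tools are the modular curves $X_0(N)$ and $\Xns(N)$, discussed in Section \ref{S:Prelim}. A curve with many nonsurjective primes gives a point of small degree and large height on one of them, and the sum of its conjugates is a rational point of the Jacobian. Many Hecke eigenspaces of the Mordell--Weil group have rank at most one, so two such sums are parallel in each of these eigenspaces. The inequality of Section \ref{S:Heights} forces them to be nearly orthogonal instead. Section \ref{S:Proof} draws the conclusions.

The inequality develops those of Mumford and Vojta \cite{Vojta}. We replace Dyson's lemma by a count of jets, in the spirit of Bost's slope method, and obtain small sections from Yuan's inequality \cite{Yuan}. Comparing a height bound with an isogeny estimate is the strategy of Bilu and Parent \cite{BP}; see also \cite{Parent}. Comparing heights on different quotients goes back to Demjanenko and Manin, and rank one quotients of these Jacobians were used by Dogra and Le Fourn \cite{DLF}.

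\section{Preliminaries}\label{S:Prelim}

Let $N>1$ be squarefree and prime to $6$. Let $X$ be $X_0(N)$, or the curve $\Xns(N)$ attached to the normalizer of a nonsplit Cartan subgroup at each $p\mid N$. The map $j\colon X\to\P^1$ has degree $\mu$ with $N\le\mu\le N^2$, and $X$ has genus $g\le\mu$. By Abramovich \cite{Abr},
\begin{equation}\label{E:gon}
\text{every nonconstant function on }X_{\mathbb C}\text{ has degree at least }7\mu/800.
\end{equation}

The Jacobian $J$ of $X$ is $\Q$-isogenous to a product of abelian varieties $A_f$, where the $f$ are newforms of weight $2$, trivial character and level dividing $N^2$ (see \cite{DLM} for $\Xns(N)$). For a prime $q\nmid N$, the Hecke correspondence $T_q$ acts on $A_f$ as $a_q(f)$. On $X_0(N)$ we also use, for $p\mid N$, the Atkin--Lehner involution $w_p$ and the correspondence $V_p$ that replaces the subgroup of order $p$ by each of the $p$ others. We have $V_p=\pi^*\pi_*-1$ for the forgetful map $\pi$ to $X_0(N/p)$, so its eigenvalues on $J$ lie in $\{p,-1\}$. All these correspondences are symmetric, and those at distinct primes commute.

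Counting conjugate newforms separately, we have $\End_\Q(J)\otimes\R=\prod_fM_{m_f}(\R)$. This algebra acts on the $g$-dimensional space of real differentials, with the Rosati involution as transpose. Trace, rank and operator norm refer to this action. A \emph{line of $f$} is a symmetric idempotent $e$ of rank one in the factor indexed by $f$. It satisfies
\[
\dim e\bigl(J(\Q)\otimes\R\bigr)=\rank A_f(\Q)/\dim A_f.
\]
By Gross--Zagier and Kolyvagin--Logachev \cite{KL}, this number equals $\operatorname{ord}_{s=1}L(f,s)$ whenever that order is at most $1$.

\begin{lemma}\label{L:rank}
If $N$ is large and its prime factors exceed $2^{10}$, then $\gg N^{1/7}$ newforms $f$ occurring in $J$ satisfy $\rank A_f(\Q)\le\dim A_f$. For $X=X_0(N)$, they can be chosen to occur in the part of $J$ fixed by all the $w_p$.
\end{lemma}

\begin{proof}
Choose $0<D<4N$ with $D\equiv3\pmod4$ such that, in $k=\Q(\sqrt{-D})$, all $p\mid N$ split if $X=X_0(N)$ and are inert otherwise. Let $y$ be the sum of the Heegner points of conductor one for $k$. On $\Xns(N)$ these are the curves with CM by $\mathcal O_k$, with the Cartan subgroups $(\mathcal O_k/p)^\times$. The divisor $y$ is rational, and on $X_0(N)$ it is fixed by the $w_p$. Its degree is $\ll2^{\omega(N)}\sqrt N\log N\ll N^{0.61}$.

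Let $\mathcal S$ be the Galois-stable set of newforms at which $y_0=(T_3-4)y\in J(\Q)\otimes\R$ has a nonzero component. For $f\in\mathcal S$, the Gross--Zagier formula in the form \cite[Theorem 1.2]{YZZ} shows that $L(f/k,s)$ has a simple zero at $1$. Hence $\rank A_f(\Q)\le\dim A_f$.

Put $L=N^{1/6}$. To each set $I$ of primes $r\nmid6N$ with $r\le L$, attach the vector $(\sum_{r\in I}a_r(f))_{f\in\mathcal S}$. These vectors lie in at most $(5L^{3/2})^{\#\mathcal S}$ half-open unit cubes. We claim that no two lie in the same cube. This gives $\#\mathcal S\gg L/(\log L)^2$, as required.

Otherwise there is a nontrivial combination $U=\sum c_rT_r$, with $c_r\in\{0,\pm1\}$, whose eigenvalues on $\mathcal S$ have absolute value less than $1$. They form a Galois-stable set of algebraic integers, so they vanish, and $Uy_0$ is torsion. Reduction modulo $3$ is injective on $J(\Q)_{\rm tors}$, so $T_3-4$ kills this group by the Eichler--Shimura relation. Thus the divisor $(T_3-4)^2Uy$ is principal. It is nonzero, because points of conductor $9r$ come only from the term $c_rT_3^2T_ry$. Its positive part has degree at most $64L^2\deg y=o(N)$, contrary to \eqref{E:gon}.
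\end{proof}

For a prime $\ell$, let $\mathcal P_\ell$ be the set of odd primes $p$ with $\bigl(\frac{-\ell}p\bigr)=1$. The next lemma extends a gonality argument used for automorphisms of modular curves (see \cite{DLM}). Its second step is a case of a theorem of Clozel and Ullmo \cite{CU}, which we prove directly.

\begin{lemma}\label{L:corr}
Suppose that the prime factors of $N$ lie in $\mathcal P_\ell$, and put $\kappa=250(\ell+1)^2$. Let $C\subset(X\times X)_{\Qb}$ be an irreducible curve that is not a fiber and has degree $m<\mu/\kappa$ over the first factor. For every non-cuspidal $(x,x')\in C$, the underlying elliptic curves are linked by an isogeny of degree at most $\mu^2$.
\end{lemma}

\begin{proof}
\emph{Step 1: $C$ commutes with $U=T_\ell^2$.} An endomorphism of $J_{\Qb}$ commutes with an open normal subgroup of $G_\Q$. On a Tate module of residue characteristic different from $\ell$, suppose that it connects the two-dimensional representations of $f$ and $f'$. A non-CM form gives a representation that is irreducible on every open subgroup \cite{Ribet}. So either both forms have CM, or $f'=f\otimes\chi$ with $\chi^2=1$ and $\chi$ unramified at $\ell$. A CM field occurring here has discriminant $-D$ with $D\mid N$ and $D\equiv3\pmod4$. Since $\bigl(\frac\ell D\bigr)=\bigl(\frac{-1}D\bigr)=-1$, the CM forms have $a_\ell=0$. In both cases $a_\ell(f)^2=a_\ell(f')^2$, so $U$ is central in $\End(J_{\Qb})$.

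View $C$ as a correspondence. For any $x,x_0$ we get
\[
UC(x)+CU(x_0)\sim CU(x)+UC(x_0).
\]
Both sides are effective of degree $2m(\ell+1)^2<7\mu/800$, so they are equal by \eqref{E:gon}. Fixing $x_0$ and varying $x$ gives $UC=CU$.

\emph{Step 2: $C$ is modular.} Let $\pi\colon\HH\to X$ be the uniformization. Call $\pi(\tau_0)$ \emph{regular} if near $\tau_0$ we can write $C(\pi(\tau))=\sum_{i=1}^m\pi(\phi_i(\tau))$ with holomorphic maps $\phi_i$ into $\HH$. All but finitely many points are regular. Since $U$ is given by M\"obius transformations, the identity $CU=UC$ shows that if $x$ is regular, then so is every point of $U(x)$. As $U$ is symmetric, the finite set of irregular non-cuspidal points is stable under $U$. All non-cuspidal $U$-orbits are infinite, so this set is empty.

A local branch of $C$ therefore continues to a holomorphic map $\phi\colon\HH\to\HH$. The transpose of $C$ also commutes with $U$, so a local inverse of $\phi$ continues as well. Hence $\phi\in\PSL_2(\R)$. Because $C$ is algebraic, $\phi$ commensurates $\PSL_2(\Z)$. It is thus given by a primitive integral matrix, of determinant $n$ say. Then $C$ maps onto the $n$-th modular correspondence on the $j$-line, and $n\le m\mu\le\mu^2$.
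\end{proof}

We next choose a convenient curve in each isogeny class, following Elkies \cite{Elkies}. Let $E/K$ be non-CM with $[K:\Q]\le d$. Let $F\subseteq K$ be the fixed field of those $\sigma\in G_\Q$ for which $\sigma E$ is $\Qb$-isogenous to $E$. The isogeny class of $E$ is the restricted product of the vertex sets of its $p$-isogeny trees, and $G_F$ acts on each tree with finite orbits. It therefore fixes a vertex or reverses an edge.

Let $M$ be the product of the finitely many primes at which no vertex is fixed. For $p\mid M$, the action on the reversed edge is a character $\epsilon_p\colon G_F\to\{\pm1\}$. It is trivial on $G_K$, which fixes the vertex of $E$. Thus the $\epsilon_p$ generate a group of order at most $[K:F]$.

Choose $E_0$ in the isogeny class whose $p$-component is a fixed vertex for $p\nmid M$ and an end of the reversed edge for $p\mid M$. Then $j(E_0)\in K$. Write $h_E$ for the absolute logarithmic height of $j(E_0)$. For $p\nmid M$, the group $G_F$ acts on the neighbors of $E_0$, that is, on the lines in $E_0[p]$, through a subgroup $G_p\subseteq\PGL_2(\F_p)$.

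Call $p\ge5$ \emph{special} if $p\mid M$ or $G_p\not\supseteq\PSL_2(\F_p)$. This depends only on the class of $E$. A special prime has \emph{Borel type} if $p\mid M$ or $G_p$ has an orbit of at most $60$ lines, and \emph{Cartan type} otherwise. In the second case, Dickson's classification places $G_p$ in the normalizer of a nonsplit Cartan subgroup.

\begin{lemma}\label{L:special}
With this notation, the following hold.
\begin{enumerate}[\rm(i)]
\item There are at most $\log_2d$ primes for which $\det\rho_{E,p^\infty}$ is not surjective.
\item The non-special $p\ge5$ for which the image of $\rho_{E,p^\infty}$ does not contain $\SL_2(\Z_p)$ have product at most $d$. In particular, there are $o(\log d)$ of them.
\item The product of the special primes is at most $(2d\max(1,h_E))^{c}$, with $c$ absolute.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) holds because the fields $K\cap\Q(\mu_{p^\infty})$ are linearly disjoint.

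For (ii), let $p\ge5$ be non-special. If the image of $G_K$ in $G_p$ contains $\PSL_2(\F_p)$, then $G_K$ fixes only one vertex, so $E$ and $E_0$ have the same $p$-component. The image of $\rho_{E,p^\infty}$ then contains $\SL_2(\Z_p)$ by Serre's lifting lemma. Hence, at each prime counted in (ii), the image of $G_K$ meets $\PSL_2(\F_p)$ in a proper subgroup, of index at least $p$. By Goursat's lemma, the image of $G_F$ contains the product of the distinct simple groups $\PSL_2(\F_p)$. Comparing indices gives (ii).

For (iii), take a model of $E_0$ over $K$. Its mod $p$ image has index at least $p$ at each special prime. Lombardo \cite{Lom} bounds its adelic index by an absolute polynomial in $[K:\Q]$ and the Faltings height, and the latter is $O(1+h_E)$.
\end{proof}

\section{Height inequalities}\label{S:Heights}

Let $Y/\Q$ be a smooth projective geometrically connected curve with Jacobian $J_Y$. Let $j\colon Y\to\P^1$ be a map over $\Q$ of degree $\nu$, unramified outside $\{0,1728,\infty\}$. Give $W=j^*\mathcal O(1)$ the Weil metric. Its height $h(x)$ is the Weil height of $j(x)$.

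Put $\xi=W/\nu$, and identify $x\in Y(\Qb)$ with $x-\xi\in J_Y(\Qb)\otimes\R$. Let $\langle\,,\rangle$ and $|\cdot|$ be the N\'eron--Tate pairing and norm for twice the theta divisor. A symmetric element of $\End_\Q(J_Y^2)\otimes\Q$ defines a quadratic form $\beta(x,x')$. We also write $\beta$ for the pullback to $Y^2$ of the corresponding symmetric $\Q$-line bundle, with its canonical adelic metric. Inequalities between forms refer to the Rosati order. If $\beta\ge0$, then this metrized bundle is nef. Subscripts denote pullback from the two factors.

The point of the next proposition is that its error term is linear in $R$.

\begin{proposition}\label{P:machine}
Let $\Lambda\ge\max(2,\nu)$ and $R\ge1$ be rational, and let
\[
V=aRW_1+bR^{-1}W_2+\beta,\qquad a,b\in\Q,\quad|a|,|b|\le\Lambda,\quad\pm\beta\le\Lambda\bigl(R|x|^2+R^{-1}|x'|^2\bigr).
\]
Let $z=(x,x')\in Y^2(\Qb)$ with $j(x),j(x')\notin\{0,1728,\infty\}$. Suppose that, over $\Qb$, the class $V$ is numerically the sum of a nef class and an effective $\Q$-divisor avoiding $z$. Then
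\[
h_V(z)\ge-\frac{Rh(x)+R^{-1}h(x')}{\Lambda}-R\Lambda^{O(1)},
\]
with an absolute implied constant.
\end{proposition}

\begin{proof}
Sums over places below carry the usual normalized weights.

\emph{Step 1: discs.} Let $j_0=j(x)$ and $r_v=\min(1,|j_0|_v,|j_0-1728|_v)$. The map $j$ is \'etale over the open disc of radius $r_v$ about $j_0$. If $v$ is archimedean, it splits over this disc, and we put $\delta_v=r_v/2$. If $v\mid p$, a theorem of Dwork and Robba \cite{DR} says that it splits over the same disc when $p>\nu$, and over the disc of radius $r_v/(\nu p^{1/(p-1)})$ when $p\le\nu$. Put $\delta_v=r_v$ and $\delta_v=r_vp^{-1-\lceil\log_p\nu\rceil}$ respectively. Then
\begin{equation}\label{E:discs}
\sum_v\log(1/\delta_v)\le2h(x)+O(\nu).
\end{equation}

Let $x_1,\dots,x_\nu$ be the points above $j_0$. Metrize $\mathcal O(x_i)$ by the Green function that equals $\log(\delta_v/|j-j_0|_v)$ on the disc of radius $\delta_v$ about $x_i$ and vanishes elsewhere. Then $x_i\cdot x_{i'}=0$ for $i\ne i'$, and $x_i^2=\sum_v\log\delta_v$. By the arithmetic Hodge index theorem \cite{YZ}, an integrable adelic divisor $D$ of degree zero satisfies $|D|^2\le-D^2$. Apply this to $x-x_i$ and average over $i$. We obtain
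\begin{equation}\label{E:NT}
|x|^2\ll h(x)+\nu.
\end{equation}
This holds at every point not above $0,1728,\infty$.

\emph{Step 2: successive minima.} Let $\Theta$ be the nef bundle on $Y$ with height $|x|^2$, and put $U=W+\Theta$. It has degree $O(\nu)$. By \eqref{E:NT}, its height is $O(\nu)$ wherever $j$ is a root of unity. Zhang's inequality \cite{Zhang} bounds $U^2$ by $2\deg U$ times the essential minimum, so $U^2\ll\nu^2$. Put
\[
\eta=\frac1{4\Lambda},\qquad B=RW_1+R^{-1}W_2,\qquad V'=V+2\eta B,\qquad H=2\Lambda(RU_1+R^{-1}U_2).
\]
The metrized bundles $H$ and $H\pm V'$ are nef, with ample underlying bundles. The geometric self-intersection of $H$ is at most $\Lambda^{O(1)}$, and its arithmetic self-intersection is
\[
H^3=24\Lambda^3(R+R^{-1})\,U^2\deg U\le R\Lambda^{O(1)}.
\]

Let $n$ be large and sufficiently divisible. Consider the lattice of sections of $nV'$ over $\Q$ with supremum norm at most $1$ at every finite place, normed by the archimedean supremum. Its rank is $r\le\Lambda^{O(1)}n^2$, since $H-V'$ is ample. Let $\chi$ be the logarithm of the volume of its unit ball divided by its covolume. Yuan's inequality \cite[Theorem 2.2]{Yuan}, which passes to nef adelic metrics by approximation, gives
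\[
\chi\ge\bigl((H+V')^3-3(H+V')^2H\bigr)\frac{n^3}6+o(n^3)\ge-2H^3n^3+o(n^3).
\]
By Minkowski's second theorem, the lattice contains independent sections $s_1,\dots,s_r$ whose logarithmic norms $\lambda_i$ satisfy
\begin{equation}\label{E:sum}
\textstyle\sum_i\lambda_i\le R\Lambda^{O(1)}n^3.
\end{equation}
Each $s_i$ is nonzero at some point $z_0$ whose two $j$-values are roots of unity. The product formula and \eqref{E:NT} give
\begin{equation}\label{E:each}
\lambda_i\ge-nh_{V'}(z_0)\ge-R\Lambda^{O(1)}n.
\end{equation}

\emph{Step 3: jets.} By hypothesis, $V+\eta B$ is ample plus an effective divisor avoiding $z$. So $n(V+\eta B)$ has a section over $\Qb$ that is nonzero at $z$. Multiply it by the sections
\[
(j_1-j(x))^{u}(j_2-j(x'))^{u'},\qquad0\le u\le\eta nR,\quad0\le u'\le\eta n/R,
\]
of $\eta nB$. We see that the sections of $nV'$ surject onto the Taylor coefficients at $z$ indexed by this box. Hence at least $\eta^2n^2$ of the $s_i$ have a nonzero coefficient in the box. By \eqref{E:sum} and \eqref{E:each}, one of these has $\lambda_i\le R\Lambda^{O(1)}n$.

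\emph{Step 4: the product formula.} Take a nonzero coefficient of that section whose index $(u,u')$ lies in the box and is minimal for the product order. It is a well-defined element of the fiber of $nV'$ at $z$. We estimate it on the products of the discs from Step 1.

At a finite place, $V'$ has a generator of constant norm on this bidisc. This is clear for the $W_i$. For $\beta$ it holds because a map from an open polydisc to an abelian variety lands in a translate of the formal group, where canonical metrics are flat. At an archimedean place, $V'$ has a generator whose logarithmic norm varies by at most $R\Lambda^{O(1)}$. Indeed, a holomorphic differential of $L^2$-norm one has bounded integrals on the inner half of an embedded disc, and the potential of $\beta$ is a Hermitian form in these integrals.

Cauchy's inequality, the product formula and \eqref{E:discs} now give
\[
nh_{V'}(z)\ge-2uh(x)-2u'h(x')-R\Lambda^{O(1)}n\ge-2\eta n\,h_B(z)-R\Lambda^{O(1)}n.
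\]
Since $h_V=h_{V'}-2\eta h_B$ and $4\eta=1/\Lambda$, the result follows.
\end{proof}

We return to the modular curve $X$.

\begin{proposition}\label{P:Vojta}
For each prime $\ell$ there is a constant $A_0$ with the following property. Suppose that the prime factors of $N$ lie in $\mathcal P_\ell$. Let $x,x'\in X(\Qb)$ be non-cuspidal points with heights $h,h'\ge\mu^{A_0}$. Let $T\in\End_\Q(J)\otimes\R$ have norm at most $1$ and rank $s\ge1$.
\begin{enumerate}[\rm(i)]
\item If no isogeny of degree at most $\mu^2$ links the underlying curves, then
\[
|\langle x,Tx'\rangle|\ll_\ell\frac{\sqrt{shh'}}{\mu}.
\]
\item Suppose that $x'\in C(x)$, where $C$ is a possibly empty product of correspondences $T_q$, $w_p$, $V_p$ at distinct primes, and the primes $q$ have product at most $\mu^2$. Then
\[
\langle x,Tx'\rangle=\frac{2h}\mu\left(\frac{\tr(TC)}{\deg C}+O(1)\right).
\]
\end{enumerate}
\end{proposition}

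\begin{proof}
With $x,x'$ fixed, we may approximate $T$ by rational endomorphisms of norm at most $2$ with $\tr(TT^t)\le2s$. We likewise approximate the parameters $R$ and $\delta$ below by rational numbers.

(i) By symmetry assume $h'\ge h$. Put $R=\sqrt{h'/h}$ and $\delta=2\sqrt s$, and consider
\[
V_0=\delta(R\xi_1+R^{-1}\xi_2)\pm\langle x,Tx'\rangle.
\]
The last bundle has degree zero on fibers and self-intersection $-2\tr(TT^t)$. So $V_0$ has positive square and positive degree on fibers, and is big. Write $V_0\equiv\sum m_iC_i$ with irreducible curves $C_i$ and rational $m_i>0$. Then $\sum m_i(C_i\cdot\xi_1)=\delta/R$.

The fibers among the $C_i$ are nef. The other curves with $C_i\cdot\xi_1<\mu/\kappa$ avoid $(x,x')$, by Lemma \ref{L:corr}. The remaining curves have total coefficient at most $\kappa\delta/\mu$. For each of them, adjunction and the Riemann--Hurwitz formula for the second projection give
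\[
C_i^2+(2g-2)C_i\cdot(\xi_1+\xi_2)\ge(2g-2)C_i\cdot\xi_2.
\]
Hence $C_i+2\mu\xi_1$ is nef. It follows that $V=V_0+2\kappa\delta R\xi_1$ is nef plus an effective divisor avoiding $(x,x')$.

Apply Proposition \ref{P:machine} with $\Lambda=10\kappa\mu$. As $Rh=h'/R=\sqrt{hh'}$, we get
\[
|\langle x,Tx'\rangle|\ll_\ell\frac{\sqrt{shh'}}\mu+\frac{\sqrt{hh'}}h\Lambda^{O(1)}.
\]
The last term is absorbed when $A_0$ is large.

(ii) The correspondence $C$ is given by a geometrically connected modular curve $Y/\Q$ and maps $\pi_1,\pi_2\colon Y\to X$ of degree $\deg C\le\mu^5$. Equip $Y$ with $j\circ\pi_1$, of degree $\nu=\mu\deg C$, and choose $y\in Y$ above $(x,x')$. By the Manin--Drinfeld theorem, both maps push the class $\xi$ of $Y$ forward to that of $X$. Therefore $\langle x,Tx'\rangle=\beta(y)$, where $\beta(y)=\langle\pi_{1*}y,T\pi_{2*}y\rangle$.

On $Y$, the bundle $\beta$ has degree $2\tr(TC)$, and $\pm\beta\le2\deg C\cdot|y|^2$. Thus $\pm(\beta-2\tr(TC)W/\nu)$ is numerically trivial. Pull it back along the first projection of $Y^2$, and apply Proposition \ref{P:machine} at $(y,y)$ with $R=1$ and $\Lambda=4\mu^6$. This gives (ii).
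\end{proof}

\section{Proof of Theorems \ref{T:main} and \ref{T:SL}}\label{S:Proof}

Fix a prime $\ell$, and let $d$ be large in terms of $\ell$. Implied constants may depend on $\ell$. Call a squarefree integer $N$ \emph{admissible} if
\[
d^{141}\le N\le d^{142},\qquad\text{and every }p\mid N\text{ lies in }\mathcal P_\ell\text{ and exceeds }\log d.
\]
Such an $N$ has $O(\log d/\log\log d)$ prime factors. Hence $120^{\omega(N)}\le d$ and $\varphi(N)\sim N$. Call $E/K$ \emph{tall} if $h_E\ge d^{284A_0}$. Then $h_E\ge\mu^{A_0}$ at every admissible level.

Let $E/K$ be tall, with $[K:\Q]\le d$. Let $N$ be admissible, with all its prime factors special for $E$ and of the same type. We define a point $P\in X(\Qb)$ above $j(E_0)$ as follows.
\begin{itemize}
\item For Cartan type, take $X=\Xns(N)$. At each $p\mid N$ choose a nonsplit Cartan subgroup normalized by $G_p$.
\item For Borel type, take $X=X_0(N)$. At $p\mid\gcd(M,N)$ choose the reversed edge. At the other $p\mid N$ choose a line in a $G_p$-orbit $O_p$ of size at most $60$.
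\end{itemize}

Let $\Omega$ be the $G_F$-orbit of $P$. A point $\sigma P\in\Omega$ is determined by its \emph{coordinates}: the signs $\epsilon_q(\sigma)$ for $q\mid M$ and, in Borel type, the images under $\sigma$ of the chosen lines in the $O_p$. Two points of $\Omega$ are related by the product of one correspondence for each coordinate at which they differ. This correspondence is $T_q$ for a sign with $q\nmid N$, it is $w_q$ for a sign with $q\mid N$, and it is $V_p$ for a line.

The $G_\Q$-orbit of $P$ consists of $[F:\Q]$ conjugates of $\Omega$, lying in distinct isogeny classes. It has at most $60^{\omega(N)}d\le d^2$ points. Let
\[
Z\in J(\Q)\otimes\R
\]
be their sum. The next lemma controls the cancellation among isogenous conjugates.

In Cartan type, call every line of a newform \emph{good}. In Borel type, call a line $e$ \emph{good} if it is an eigenvector of the $w_p$ and $V_p$ just used and, for each $p\mid\gcd(M,N)$, either $w_pe=e$ or $\epsilon_p$ lies in the group generated by the $\epsilon_q$ with $q\mid M$ and $q\nmid N$.

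\begin{lemma}\label{L:flat}
Given good lines $e_f$ of distinct newforms $f$, all but $O(d^{20})$ of them satisfy
\[
|e_fZ|^2\ge d^{-6}h_E/\mu.
\]
\end{lemma}

\begin{proof}
Let $e$ be a good line. For each coordinate $q$, let $t_q$ be the eigenvalue on $e$ of the associated correspondence, divided by its degree. Put
\[
m(e)=\sum_{P_1,P_2\in\Omega}\ \prod_{q\,:\,P_1,P_2\text{ differ at }q}t_q.
\]
We first show that $m(e)\ge d^{-6}$.

Let $\Gamma_q$ be the matrix, indexed by the possible values of the coordinate $q$, with $1$ on the diagonal and $t_q$ elsewhere. It is positive semidefinite, and $m(e)$ is the value of the form $\bigotimes_q\Gamma_q$ on the indicator vector of $\Omega$. Choose a set $Q$ of primes $q\mid M$, $q\nmid N$, whose characters form a basis of the group generated by all such $\epsilon_q$. Then $\#Q\le\log_2d$. Write $I$ for an identity matrix and $\mathbf1$ for an all-ones matrix.
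\begin{itemize}
\item For $q\in Q$ we have $|t_q|\le2\sqrt q/(q+1)\le2\sqrt2/3$, so $\Gamma_q\ge I/18$.
\item For a line coordinate we have $t_p\in\{1,-1/p\}$ and $\#O_p\le60$. As $p$ is large, $\Gamma_p\ge\mathbf1/120$.
\item For a sign with $w_pe=e$ we have $\Gamma_p=\mathbf1$.
\end{itemize}
Substitute these lower bounds into the tensor product. Only pairs $P_1,P_2$ that agree on $Q$ survive. Since $e$ is good, such pairs agree at every coordinate not covered by the list. All surviving terms are therefore positive, and
\[
m(e)\ge18^{-\#Q}120^{-\omega(N)}\ge d^{-6}.
\]

Now let $T$ be the sum of the $s\ge1$ lines that violate the asserted inequality. Expand $|TZ|^2=\langle Z,TZ\rangle$ over the at most $d^4$ pairs of conjugates of $P$. For pairs in different isogeny classes, use Proposition \ref{P:Vojta}(i). By Galois invariance, the other pairs reduce to pairs in $\Omega$.

For a pair in $\Omega$, let $n$ be the product of the primes $q\nmid N$ at which the two points differ. If $n\le\mu^2$, use Proposition \ref{P:Vojta}(ii). If $n>\mu^2$, then part (i) applies, because the curves are non-CM. In that case $|\prod t_q|\ll n^{-1/3}\le\mu^{-2/3}$ for each line. Since $s\le\mu$, inserting the corresponding terms of the $m(e)$ costs only $O(\sqrt s)$ per pair. Altogether,
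\[
|TZ|^2=\frac{2h_E}\mu\Bigl([F:\Q]\sum_em(e)+O(d^4\sqrt s)\Bigr)\ge\frac{2h_E}\mu\Bigl(sd^{-6}-O(d^4\sqrt s)\Bigr).
\]
The left side is less than $sd^{-6}h_E/\mu$. Hence $s\ll d^{20}$.
\end{proof}

For each curve $E$, fix a set $B_E$ of at most $\log_2d$ primes dividing $M$ whose characters generate all the $\epsilon_p$.

\begin{proposition}\label{P:key}
Let $E$ and $E'$ be tall non-CM curves over fields of degree at most $d$, where $d$ is large in terms of $\ell$. Let $N$ be admissible.
\begin{enumerate}[\rm(i)]
\item If all $p\mid N$ have Borel type for both curves, or all have Cartan type for both, then $E$ and $E'$ lie in the same class.
\item It is impossible for all $p\mid N$ to have Borel type for $E$ and lie outside $B_E$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Suppose that the classes differ, and form $Z$ and $Z'$ on the same curve $X$. Lemma \ref{L:rank} gives $\gg d^{141/7}$ newforms $f$ with $\rank A_f(\Q)\le\dim A_f$. Each has a line $e_f$ that is good for $E$ and a line $e_f'$ that is good for $E'$. Indeed, on $X_0(N)$ we may diagonalize the relevant $V_p$ on the nonzero subspace fixed by the relevant $w_p$. By Lemma \ref{L:flat}, there remain $s\gg d^{141/7}$ of these forms with
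\[
|e_fZ|^2\ge d^{-6}h_E/\mu\qquad\text{and}\qquad|e_f'Z'|^2\ge d^{-6}h_{E'}/\mu.
\]

Choose $u_f\in M_{m_f}(\R)$ with $u_fu_f^t=e_f$ and $u_f^tu_f=e_f'$. The vectors $e_fZ$ and $u_fZ'$ lie in $e_f(J(\Q)\otimes\R)$, which has dimension one. After changing the sign of $u_f$ if necessary, we therefore have $\langle Z,u_fZ'\rangle=|e_fZ|\,|e_f'Z'|$.

The operator $T=\sum u_f$ has norm $1$ and rank $s$. No conjugate of $E$ is isogenous to a conjugate of $E'$, so Proposition \ref{P:Vojta}(i) applies to all the at most $d^4$ pairs of points. Thus
\[
sd^{-6}\,\frac{\sqrt{h_Eh_{E'}}}\mu\le\langle Z,TZ'\rangle\ll d^4\sqrt s\,\frac{\sqrt{h_Eh_{E'}}}\mu.
\]
This gives $s\ll d^{20}$, a contradiction.

(ii) Suppose otherwise. Since $N$ avoids $B_E$, the line of every newform of level exactly $N$ is good. Iwaniec and Sarnak \cite{IS} show that, for squarefree $N\to\infty$ with $\varphi(N)\sim N$, a positive proportion of these newforms have $L(f,1)\ne0$. For these $\gg N$ forms the group $A_f(\Q)$ is finite, so $e_fZ=0$. This contradicts Lemma \ref{L:flat}.
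\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Fix $t\ge1$, let $\ell$ run over the first $t$ primes, and put $\mathcal P=\bigcup_\ell\mathcal P_\ell$. This set has density $1-2^{-t}$. Fix $\gamma>1$ and put $x=\gamma\lambda(d)$. There are $(\gamma+o(1))\log_2d$ primes up to $x$. Let $\mathcal I=\mathcal P\cap(\log d,x]$. Then
\[
\#\mathcal I=\bigl(\gamma(1-2^{-t})+o(1)\bigr)\log_2d.
\]
Suppose that a subset of $\mathcal I$ does not contain the prime factors of any admissible level, for any of our $\ell$. Its intersection with each $\mathcal P_\ell$ then has product less than $d^{141}$, so it has $o(\log d)$ elements.

Let $s(E/K)>x$. By Lemma \ref{L:special}(i) and (ii), all but at most $(1+o(1))\log_2d$ of the primes up to $x$ are special. As $\gamma>1$, their product eventually exceeds any fixed power of $d$. By Lemma \ref{L:special}(iii), $E$ is tall for each of our $\ell$.

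(a) Take $\gamma=1+\varepsilon$, and let $r$ be the least integer exceeding $2+2/\varepsilon$. Suppose that there are $r$ such curves in distinct classes. To each curve attach the set of pairs $(p,\text{type of }p)$ with $p\in\mathcal I$ special. Each of these sets has at least $(\varepsilon-2^{-t}\gamma-o(1))\log_2d$ elements. By Proposition \ref{P:key}(i), any two of them meet in $o(\log d)$ elements. They all lie in a set of size at most $(2\gamma+o(1))\log_2d$. Hence
\[
r(\varepsilon-2^{-t}\gamma)\le2(1+\varepsilon)+o(1).
\]
This is false when $t$, and then $d$, are large in terms of $\varepsilon$.

(b) Take $\gamma=5$ and $t=3$, so that $\#\mathcal I=(35/8+o(1))\log_2d$. By Proposition \ref{P:key}(ii), at most $(1+o(1))\log_2d$ primes of $\mathcal I$ have Borel type for $E$. So all but at most $(2+o(1))\log_2d$ of them have Cartan type. Two curves with $s(E/K)>x$ therefore share at least $(3/8-o(1))\log_2d$ primes of Cartan type in $\mathcal I$. By Proposition \ref{P:key}(i), they lie in the same class.
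\end{proof}

\begin{proof}[Proof of Theorem \ref{T:SL}]
Take $\ell=2$ and $x=C\log d$. Suppose that three curves in distinct classes have $s'(E/K)>x$. By Lemma \ref{L:special}(ii), the primes in $\mathcal P_2\cap(\log d,x]$ that are special for all three have product at least $d^{(C-1)/2-3-o(1)}$. If $C$ is large, Lemma \ref{L:special}(iii) shows that the curves are tall.

At each of these primes, two of the three curves have the same type. There are six choices of a pair and a type. For large $C$, one choice accounts for primes with product at least $d^{141}$. These contain the prime factors of an admissible level, contrary to Proposition \ref{P:key}(i).
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:sup}]
The lower bound is Example \ref{Ex}. Suppose that the lower limit exceeds $5$. Since $\lambda(d+1)\sim\lambda(d)$, for every large $d$ there is then a curve $E_d/K_d$ with $[K_d:\Q]\le d$ and $s(E_d/K_d)>5\lambda(d+1)$. By Theorem \ref{T:main}(b), the curves $E_d$ and $E_{d+1}$ lie in the same class. So all the $E_d$ with $d$ large lie in one class, which has finitely many special primes by Theorem \ref{T:Serre}. Lemma \ref{L:special} now shows that $E_d$ has at most $(1+o(1))\log_2d$ nonsurjective primes. Thus $s(E_d/K_d)\le(1+o(1))\lambda(d)$, a contradiction.
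\end{proof}

\end{document}
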